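\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\tpoint}[1]{\vspace{3mm}\par\refstepcounter{subsection}{\bf \thesubsection.} {\em #1. ---} }
\newcommand{\epoint}[1]{\vspace{3mm}\par\refstepcounter{subsection}{\bf \thesubsection.} {\em #1.} }
\newcommand{\bpoint}[1]{\vspace{3mm}\par\refstepcounter{subsection}{\bf \thesubsection.} {\bf #1.} }
\newcommand{\bpf}{\noindent {\em Proof.  }}
\newcommand{\epf}{\qed \vspace{+10pt}}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\ZZZ}{\mathcal{Z}}
\newcommand{\tX}{\tilde{X}}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\trdeg}{\operatorname{tr.deg}}

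\begin{document}
\pagestyle{plain}
\title{One relation for every twelve points: singular fibers, semistable fibrations, and the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The twelve nodal members of a pencil of plane cubics satisfy one relation; the resulting divisor in $\Sym^{12}\proj^1$ was studied by Zariski and Vakil. We show that this is the extreme case of a rule valid in every genus. The $n$ singular fibers of a non-isotrivial semistable fibration over $\proj^1$ satisfy at least $n/12$ independent algebraic relations, with equality only for a pencil of cubics. In particular they are never in general position. If they satisfy just one relation, they lie over the same points as the singular fibers of a rational elliptic fibration.

The proof rests on a positivity theorem for quadratic differentials with small residues, whose threshold does not depend on the genus. The same theorem shows that a smooth cover of $\Mbar_{g,k}$, branched only along the boundary and to order at least $7$ there, is Kobayashi hyperbolic, has nef and big cotangent bundle, and has only subvarieties of general type. The number $7$ is optimal.
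\end{abstract}
\maketitle
\tableofcontents

{\parskip=10pt

\section{Introduction}

Which finite subsets of $\proj^1$ can lie under the singular fibers of a family of curves? In \cite{vakil}, Vakil studies this question for rational elliptic fibrations with nodal fibers. The answer is a divisor $\ZZZ\subset\Sym^{12}\proj^1$, which he identifies with several loci of branch points, and he asks about other elliptic fibrations. Here we consider semistable fibrations of all genera at once. We prove the sharp lower bound, proportional to the number of singular fibers, for the number of relations among them. We also determine all the divisors that occur.

The relations come from the residue theorem, applied to global quadratic differentials along the fibers. To count them, we must know that such differentials remain plentiful when their residues at the nodes are made to vanish to a fixed fractional order. We deduce this from the Hodge index theorem. It is really a statement about the cotangent bundle of the moduli space of curves, and it has consequences there as well.

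\epoint{Outline of the paper}
Section \ref{results} contains the statements. In Section \ref{nodes} we bound how deeply a curve on a fibered surface can enter the nodes of the fibers, and in Section \ref{bundles} we turn this into positivity of vector bundles. Section \ref{line} treats points on the projective line, and Section \ref{covers} treats covers of the moduli space. Earlier work is discussed in Section \ref{earlier}, and open questions in Section \ref{questions}.

\section{Definitions and results}
\label{results}

We work over $\C$. The moduli space $\Mbar_{g,k}$ is taken as a stack, with boundary $\Delta$.

\bpoint{Semistable fibrations and their singular sets}
A {\em semistable fibration} is a morphism from a smooth projective surface to a curve, whose fibers are connected reduced nodal curves of genus $g\geq1$ containing no $(-1)$-curves. Its {\em singular set} $S$ is the set of points with singular fiber. When the base is $\proj^1$, we use any coordinate $t$ in which $\infty\notin S$, so that $S\subset\C$. For $T\subset S$ put
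$$
\rho(T)=\#T-\trdeg\bigl(\Q(S)/\Q(S\setminus T)\bigr).
$$
This is the number of independent algebraic relations on the points of $T$ once the other points of $S$ are given. In particular $\rho(S)$ is the number of relations on $S$.

\tpoint{Theorem}\label{twelve}
{\em Let $S$ be the singular set of a non-isotrivial semistable fibration over $\proj^1$, of any genus. Then for every non-empty $T\subset S$,
$$
\rho(T)\geq \#T/12 .
$$
Equality can hold only for a rational elliptic fibration with twelve nodal fibers, with $T=S$.}

Equality does hold for a very general point of $\ZZZ$, since $\ZZZ$ is a divisor \cite{vakil}. Taking $\#T=1$, we see that each point of $S$ is algebraic over the field generated by the others. So a semistable fibration that is smooth outside a set of algebraically independent points is isotrivial, however large the set and the genus may be.

\tpoint{Theorem}\label{one}
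{\em If moreover $\rho(S)=1$, then $S$ is also the singular set of a semistable rational elliptic fibration. The Jacobian of the original fibration is isogenous to the product of a constant abelian variety and a power of this elliptic curve.}

\tpoint{Corollary}
{\em Let $\Sigma\subset\Sym^n\proj^1$ be a closed irreducible subvariety whose general point is the singular set of a non-isotrivial semistable fibration. Then $\Sigma$ has codimension at least $n/12$. If $\Sigma$ is a divisor, then $n\leq12$ and $\Sigma$ is swept out by rational elliptic fibrations. If also $n=12$, then $\Sigma$ is the closure of $\ZZZ$.}

\bpf
A very general point $S$ of $\Sigma$ has $\trdeg\Q(S)\geq\dim\Sigma$. Apply Theorems \ref{twelve} and \ref{one} to it.
\epf

\epoint{Remark}
One unstable fiber is enough to destroy all the relations. The curve $y^2=(x-t)\prod_{i=1}^{2g}(x-a_i)$ has semistable reduction at every finite $t$, and its nodal fibers lie over the arbitrary distinct points $a_i$.

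\bpoint{Covers of the moduli space}
A {\em smooth level cover} is a finite surjective morphism $Y\to\Mbar_{g,k}$, with $Y$ a smooth projective variety, which in local analytic coordinates has the form
$$
(y_1,\dots,y_r,z)\longmapsto(y_1^{N_1},\dots,y_r^{N_r},z).
$$
Here the first $r$ coordinates on the target define the branches of $\Delta$, and $r=0$ away from $\Delta$. We call the $N_i$ the {\em orders} of the cover. Looijenga's Prym level structures \cite{looijenga} give examples with arbitrarily large orders.

\tpoint{Theorem}\label{seven}
{\em Let $Y\to\Mbar_{g,k}$ be a smooth level cover of positive dimension, all of whose orders are at least $7$.
\begin{enumerate}
\item[(a)] The bundle $\Omega_Y$ is nef. The augmented base locus of $\oh(1)$ on $\proj(\Omega_Y)$ lies over $\Delta$; in particular $\Omega_Y$ is big.
\item[(b)] Every subvariety of $Y$ is of general type.
\item[(c)] $Y$ is Kobayashi hyperbolic.
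\end{enumerate}
If instead $g\geq1$ and the orders at non-separating nodes are at most $6$, then (b) and (c) fail.}

\bpoint{Quadratic differentials and their residues}\label{setup}
Let $\pi:X\to B$ be a family of stable $k$-pointed curves of genus $g$ over a smooth projective curve, with smooth generic fiber. Let $\om$ be the relative dualizing sheaf, $D$ the sum of the marked sections, and $F$ a fiber. Put
$$
d=2g-2+k,\qquad L=\om(D),\qquad \ka=L^2,\qquad E=\pi_*(\om\otimes L).
$$
At a node $p$ of a fiber, $X$ has local equation $uv=t^{m_p}$. Put $\delta=\sum_p m_p$ and $\lambda=\deg\pi_*\om$. We write $\tX$ for the minimal resolution of $X$.

We use the following facts from \cite{acg}. The divisor $L$ is nef, the class $\ka$ is ample on $\Mbar_{g,k}$, and the cotangent line classes $\psi_i$ are nef. The bundle $E$ is the pullback of $\Omega_{\Mbar_{g,k}}(\log\Delta)$.

Near $p$, a local section of $E$ can be written
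\begin{equation}\label{expand}
s=\Bigl(f_0(t)+\sum_{i>0}f_i(t)u^i+\sum_{i>0}f_{-i}(t)v^i\Bigr)\Bigl(\frac{du}{u}\Bigr)^2 .
\end{equation}
Its {\em residue} is $\Res_p s=f_0 \bmod t^{m_p}$. Let $t_p$ be a local equation for the branch of $\Delta$ along which $p$ persists. Up to a universal sign, which we ignore, $\Res_p s$ is the coefficient of $dt_p/t_p$ in $s$, taken modulo $t_p$. In particular the residues at the nodes of one fiber are linearly independent functionals on the corresponding fiber of $E$.

Given integers $0\leq r_p\leq m_p$, let $E\langle r_p\rangle\subset E$ be the subsheaf of sections with $\Res_p s\equiv0 \bmod t^{r_p}$ for all $p$. Its formation commutes with finite base change, which multiplies $m_p$ and $r_p$ by the ramification index. We write $\mu$ for the least slope of a non-zero quotient bundle; base change multiplies $\mu$ by the degree. Thus $\mu(E\langle r_p\rangle)$ is defined for rational $r_p$ too: clear denominators by a base change, and divide by its degree.

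\tpoint{Theorem}\label{positive}
{\em
\begin{enumerate}
\item[(a)] For every such family with $E\neq0$,
$$
\mu\bigl(E\langle m_p/7\rangle\bigr)\geq\frac{\ka}{7d(d+2)}.
$$
\item[(b)] If $k=0$ and the family is not isotrivial, then $\mu(E\langle 1/6\rangle)>0$.
\end{enumerate}}

Part (b) gives Theorem \ref{twelve}, and part (a) gives Theorem \ref{seven}.

\section{Curves through the nodes}
\label{nodes}

We keep the notation of Section \ref{setup}. Let $Z\subset X$ be an irreducible curve of degree $e>0$ over $B$. Consider the branches of $Z$ through a node $p$, as Puiseux series in $t$, counting conjugate series separately. The {\em position} of a branch is the rational number $x=\ord_t u$, which lies strictly between $0$ and $m_p$. If the positions are $x_1,x_2,\dots$, put
$$
h_p(Z)=\sum_i\min(x_i,m_p-x_i),\qquad
G_p(Z)=\sum_{i,j}\frac{\min(x_i,x_j)\,\bigl(m_p-\max(x_i,x_j)\bigr)}{m_p}.
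$$
Write $h=\sum_p h_p(Z)$ and $G=\sum_pG_p(Z)$. The surface $X$ is $\Q$-factorial, so $Z^2$ is defined.

\tpoint{Lemma}\label{adjunction}
{\em We have $\om\cdot Z+Z^2\geq G$, with equality if $Z$ is a section.}

\bpf
Both sides are multiplied by the degree under base change. So we may replace $Z$ by a sum of distinct sections $\sigma_i$. Over $p$, the resolution $\tX$ contains a chain of $(-2)$-curves $C_1,\dots,C_{m_p-1}$, and a section of position $x$ meets $C_x$ transversely. The inverse of the Cartan matrix of the chain has entries $\min(x,y)(m_p-\max(x,y))/m_p$. Hence, for the proper transforms $\tilde\sigma_i$,
$$
Z^2=\sum_{i,j}\tilde\sigma_i\cdot\tilde\sigma_j+G.
$$
Finally $\tilde\sigma_i^2=-\om\cdot\sigma_i$ by adjunction, and $\tilde\sigma_i\cdot\tilde\sigma_j\geq0$ for $i\neq j$.
\epf

\tpoint{Proposition}\label{twosevenths}
{\em If $d\geq2$, then
$$
L\cdot Z\geq\frac27\,(h+D\cdot Z)+\frac{e\ka}{7d(d+2)}.
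$$}

\bpf
Base change to the normalization of $Z$, and replace $Z$ by the tautological section. This preserves $L\cdot Z$, $D\cdot Z$, $h$ and $e\ka$. So we may assume $e=1$.

The divisor $L-dZ$ has degree $0$ on $F$. The Hodge index theorem therefore gives $\ka-2d\,L\cdot Z+d^2Z^2\leq0$. By Lemma \ref{adjunction}, $Z^2=G+D\cdot Z-L\cdot Z$. Substituting,
\begin{equation}\label{index}
L\cdot Z\geq\frac{d}{d+2}\,(G+D\cdot Z)+\frac{\ka}{d(d+2)}.
\end{equation}
If $Z$ is a marked section, then $L\cdot Z=G=h=0$. In that case (\ref{index}) says $D\cdot Z\leq-\ka/d^2$, which suffices.

Otherwise $D\cdot Z\geq0$. Also $h\leq2G$, since $\min(x,m-x)\leq2x(m-x)/m$. If $d\geq3$, then $d/(d+2)>4/7$, and we are done.

Suppose $d=2$. Then $\delta\leq6\ka$, by the standard relations among divisor classes in the three cases:
$$
\Mbar_{0,4}:\ \delta=3\ka;\qquad
\Mbar_{1,2}:\ \delta=12\lambda+\delta_{\rm sep},\ \ \ka=2\lambda+\delta_{\rm sep};\qquad
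\Mbar_{2}:\ 5\ka=\delta+6\delta_{\rm sep}.
$$
Here $\delta_{\rm sep}\geq0$ is the contribution of the separating nodes. Hence $G\leq\delta/4\leq3\ka/2$, and by (\ref{index}),
$$
\frac27(h+D\cdot Z)\leq\frac12(G+D\cdot Z)+\frac{G}{14}
\leq L\cdot Z-\frac{\ka}{8}+\frac{3\ka}{28}=L\cdot Z-\frac{\ka}{56}.
$$
\epf

The next estimate gains a little by using all the conjugate branches of $Z$ together.

\tpoint{Proposition}\label{onethird}
{\em If $k=0$ and the family is not isotrivial, then
$$
\om\cdot Z\geq\frac13\sum_p\frac{h_p(Z)}{m_p}+\frac{e\ka}{21\,d(d+2)}.
$$}

\bpf
Put $U_p=h_p(Z)/m_p$ and $U=\sum_pU_p$. We claim that
$$
G_p\geq U_p^2\qquad\text{and}\qquad G_p\geq U_p.
$$
The first inequality holds term by term. For the second, let $\nu_i$ be the number of branches with position $x_i$. The terms of $G_p$ with first index $i$ and with $x_j=x_i$ add up to at least $\nu_i\min(x_i,m_p-x_i)/2$. So it is enough to know that $\nu_im_p\geq2$. This is clear if $m_p\geq2$. If $m_p=1$, then $x_i$ is not an integer, so the branch has a distinct conjugate with the same position.

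The slope inequality $\ka\geq(4-4/g)\lambda$ (\cite{ch}, \cite{xiao}) and the relation $12\lambda=\ka+\delta$ give $\delta\leq5\ka$. There are at most $\delta$ nodes, so Cauchy--Schwarz and the claim give
$$
U^2\leq5\ka\,G,\qquad U\leq G.
$$
Since $\ka>0$, Lemma \ref{adjunction} and the Hodge index theorem give
$$
G\leq\om\cdot Z+(\om\cdot Z)^2/\ka .
$$
If $\om\cdot Z<\frac7{20}U$, then $G>0$, and these inequalities yield $G<(\frac7{20}+\frac{49}{80})G=\frac{77}{80}G$. This is absurd, so
$$
\om\cdot Z\geq\tfrac{7}{20}\,U.
$$
We also have $\om\cdot Z\geq e\ka/(d(d+2))$, by (\ref{index}) applied after base change. Add $20/21$ times the first of these two bounds to $1/21$ times the second.
\epf

\section{From curves through the nodes to quadratic differentials}
\label{bundles}

We need the semipositivity theorem of Fujita, Kawamata and Viehweg in the following form. {\em Suppose $\Gamma$ is an effective $\Q$-divisor with $(\tX,\Gamma)$ klt, and $M$ is a line bundle on $\tX$ with $M-\Gamma$ nef and big. Then the direct image of $\om_{\tX/B}\otimes M$ is a nef bundle on $B$.} See \cite{viehweg} Chapter 2 or \cite{cp} Section 6; the nef and big case reduces to the ample case by Kodaira's lemma.

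\tpoint{Proposition}\label{criterion}
{\em Assume $d\geq2$. Let $\ep_p$ and $\eta$ be rational numbers in $[0,1/3]$, and let $\beta$ be a real number. Suppose that every irreducible curve $Z\subset X$ of degree $e>0$ over $B$ satisfies
\begin{equation}\label{hyp}
L\cdot Z\geq\sum_p\ep_ph_p(Z)+\eta\,D\cdot Z+e\beta .
\end{equation}
Then $\mu(E\langle\ep_pm_p/2\rangle)\geq\beta$.}

\bpf
Fix a rational number $\beta'<\beta$. The hypothesis persists under a Galois base change, with $\beta$ multiplied by the degree, because the components of the preimage of $Z$ are conjugate. So we may assume that all $m_p$ are even, and that $\beta'$ and all $\ep_pm_p/2$ are integers.

Let $C_{p,1},\dots,C_{p,m_p-1}$ be the chain over $p$ in $\tX$, and put
$$
A=\sum_p\ep_p\sum_j\min(j,m_p-j)\,C_{p,j},\qquad P=L-A-\eta D-\beta F.
$$
We check that $P$ is nef on $\tX$.
\begin{itemize}
\item The coefficients of $A$ along a chain are a concave function of $j$. So $A\cdot C_{p,j}\leq0$, and $P\cdot C_{p,j}\geq0$.
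\item Let $C$ be any other component of a fiber, of genus $\gamma$ and with $\nu$ special points (nodes and markings). Then $L\cdot C=2\gamma-2+\nu$ and $(A+\eta D)\cdot C\leq\nu/3$. So $P\cdot C\geq2\gamma-2+2\nu/3\geq0$ by stability.
\item The function $\min(x,m_p-x)$ is linear between consecutive integers, as $m_p$ is even. Hence $A$ has degree $\sum_p\ep_ph_p(Z)$ on the proper transform of a horizontal curve $Z$. By (\ref{hyp}), $P$ has non-negative degree there.
\end{itemize}
Since $P\cdot F=d-\eta k>0$, the divisor $P+(\beta-\beta')F$ is nef and big. Apply semipositivity with
$$
M=L-\lfloor A\rfloor-\beta'F,\qquad \Gamma=A-\lfloor A\rfloor+\eta D.
$$
The pair is klt because $\Gamma$ has normal crossings and coefficients less than $1$. We find that the direct image $E'$ of $\om\otimes L(-\lfloor A\rfloor)$ has $\mu(E')\geq\beta'$.

The order of the differential (\ref{expand}) along $C_{p,j}$ is the least order of any of its terms, and so is at most $\ord_tf_0$. Taking $j=m_p/2$ shows that $E'\subset E\langle\ep_pm_p/2\rangle$. These bundles have the same rank, so the larger one also has $\mu\geq\beta'$. Now let $\beta'$ tend to $\beta$.
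\epf

\noindent{\em Proof of Theorem \ref{positive}.}
For (a) with $d\geq2$, take $\ep_p=\eta=2/7$ and use Proposition \ref{twosevenths}. The remaining case is $(g,k)=(1,1)$. There $E$ is a line bundle of degree $\delta/6$, and $\ka=\delta/12$. So $E\langle m_p/7\rangle$ has degree $\delta/42\geq\ka/21$.

For (b), take $\ep_p=1/(3m_p)$ and $\eta=0$, and use Proposition \ref{onethird}.
\epf

\section{Points on the projective line}
\label{line}

In this section $\tX\to\proj^1$ is a non-isotrivial semistable fibration with singular set $S\subset\C$. If $g\geq2$, we let $X$ be its stable model, with $k=0$. If $g=1$, we pass to the Jacobian fibration, which has the same singular fibers, and take $k=1$. Write $K=\Omega_{\proj^1}$.

For $a\in S$, define a non-zero functional on the fiber $E|_a$ by
$$
N_a=\sum_{\pi(p)=a}m_p\Res_p.
$$
Using the frame $dt$, we also regard $N_a$ as a functional on $H^0(E\otimes K)$. For $T\subset S$, let $c(T)$ be the dimension of the span of the $N_a$, $a\in T$, in $H^0(E\otimes K)^\vee$.

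\tpoint{Lemma}\label{relations}
{\em We have $\rho(T)\geq c(T)$.}

\bpf
Let $\partial$ be a derivation of the field $\C$. Extend it to $\oh_{\proj^1}$ by $\partial t=0$. The moduli stack and its boundary are defined over $\Q$. So we may pull back logarithmic forms along the classifying map and contract them with $\partial$. This gives an $\oh$-linear map $E\to\oh(S)$.

\'Etale locally at $a\in S$, the function $t_p$ pulls back to a unit times $(t-a)^{m_p}$. So $dt_p/t_p$ is sent to $-m_p\,\partial a/(t-a)$ plus a regular function, while regular forms are sent to regular functions. A section $s\in H^0(E\otimes K)$ is therefore sent to a $1$-form with residue $-N_a(s)\,\partial a$ at $a$, and no poles outside $S$. By the residue theorem,
$$
\sum_{a\in S}N_a(s)\,\partial a=0 .
$$
As $\partial$ ranges over the derivations vanishing on $\Q(S\setminus T)$, the vectors $(\partial a)_{a\in T}$ fill a subspace of $\C^T$ of codimension $\rho(T)$. We have found $c(T)$ independent linear equations satisfied by this subspace.
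\epf

\tpoint{Lemma}\label{degrees}
{\em Suppose $g\geq2$. Then $E=E^+\oplus E^-$, where $E^+$ is a sum of line bundles of degree at least $2$, and every $N_a$ vanishes on $E^-$.}

\bpf
Put $M=K_{\tX}+F=\om-F$. Since $\lambda>0$, the bundle $\pi_*\om$ has a summand of positive degree, so $M$ is effective. An irreducible curve $C$ with $M\cdot C<0$ would then have $C^2<0$ and $K_{\tX}\cdot C<-F\cdot C\leq0$. It would be a $(-1)$-curve in a fiber. So $M$ is nef. By the Leray sequence and Serre duality,
\begin{equation}\label{leray}
H^1(\proj^1,E(-3))\subset H^1(\tX,K_{\tX}+M)=H^1(\tX,-M)^\vee .
\end{equation}
If $M^2>0$, the right side vanishes by Kawamata--Viehweg, and we take $E^+=E$.

Suppose $M^2=0$. Then $M\cdot K_{\tX}=2-2g<0$, so $h^0(jM)$ is unbounded by Riemann--Roch. The moving part of $|jM|$ has square zero and is orthogonal to $M$. It therefore defines a fibration $\phi:\tX\to C$ whose general fiber $R$ has $M\cdot R=0$. As $M\cdot F>0$, the curve $R$ is not a fiber of $\pi$, and $K_{\tX}\cdot R=-F\cdot R<0$. Hence $R\cong\proj^1$ and $F\cdot R=2$.

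Thus $(\phi,\pi):\tX\to C\times\proj^1$ has degree $2$. Its covering involution $\iota$ is biregular, by uniqueness of the relatively minimal model. Let $E^\pm$ be the eigenbundles of $\iota$. The functionals $N_a$ are $\iota$-invariant, so they vanish on $E^-$.

The nef bundle $M$ has degree $0$ on every component of every fiber of the ruling $\phi$. So $M=\phi^*M_0$, and $H^1(\tX,-M)=H^1(C,M_0^{-1})$. The involution acts on $M_0$ by a constant. This constant is $-1$, because $\iota$ acts by $-1$ on the fiber of $K_{\tX}$ at a fixed point on $R$. So the right side of (\ref{leray}) has no non-zero invariants, and $H^1(E^+(-3))=0$.
\epf

\noindent{\em Proof of Theorem \ref{twelve}.}
If $g=1$, then $E=\oh(2\lambda)$ and $\#S\leq\delta=12\lambda$. So
$$
c(T)=\min(\#T,\,2\lambda-1)\geq\#T/12 .
$$
Equality forces $\lambda=1$ and $\#T=12$, which is the case of a rational elliptic fibration with twelve nodal fibers. By Lemma \ref{relations}, it remains to prove that $c(T)>\#T/12$ when $g\geq2$.

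First, let $Q$ be a non-zero quotient bundle of $E$. Suppose that $N_a$ factors through $Q$ for $\ell$ points $a\in S$. We claim that
\begin{equation}\label{sixth}
\deg Q>\ell/6 .
\end{equation}
Make a base change of some degree $r$, with all ramification indices over $S$ divisible by $6$. At a point of index $6j$ over such an $a$, the functional $N_a$ induces a surjection from the pullback of $Q$ to $\oh/\mathfrak m^j$. This surjection kills the image of $E\langle1/6\rangle$. So that image has colength at least $r\ell/6$ in the pullback of $Q$. It has positive degree by Theorem \ref{positive}(b), which proves (\ref{sixth}).

Now put $V=E^+\otimes K$. It is globally generated, by Lemma \ref{degrees}. Let $V_0\subset V$ be the subsheaf generated by the global sections killed by all $N_a$ with $a\in T$. These sections are exactly $H^0(V_0)$, and $H^1(V_0)=0$. Hence
$$
c(T)=h^0(V/V_0).
$$
Write $V/V_0$ as the sum of a torsion sheaf of length $\tau$ and a bundle $Q\otimes K$. All summands of $Q$ have degree at least $2$, so
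$$
c(T)=\tau+\deg Q-\rank Q\geq\tau+\tfrac12\deg Q.
$$
Each $N_a$ with $a\in T$ factors through $V/V_0$, and so all but at most $\tau$ of them factor through $Q$. If $Q=0$, this gives $c(T)\geq\#T$. Otherwise (\ref{sixth}) gives
$$
c(T)>\tau+(\#T-\tau)/12\geq\#T/12 .
$$
\epf

\noindent{\em Proof of Theorem \ref{one}.}
We have $c(S)=1$. If $g=1$, then $\lambda=1$ and we are done. So suppose $g\geq2$.

The derivative of the classifying map is a map $E\to K(S)$ with residue $N_a$ at $a$. A section of $K^2(S)$ is determined by its polar parts. So the image of $H^0(E\otimes K)$ in $H^0(K^2(S))$ is a line $\C q$. By Lemma \ref{degrees}, no $N_a$ vanishes on $H^0(E\otimes K)$. Hence $q$ has a pole at every point of $S$.

Over $\proj^1\setminus S$, write the variation of Hodge structure $R^1\pi_*\Q$ as the sum of its constant part and a complement $\mathbb V$. The extended Hodge bundle $H$ of $\mathbb V$ is non-zero, and is a sum of line bundles of positive degree \cite{fujita}. The Higgs field of $\mathbb V$ is the composition
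$$
\theta:\Sym^2H\to E\to K(S).
$$
The logarithmic Higgs bundle $(H\oplus H^\vee,\theta)$ is polystable of degree $0$, and it determines the local system $\mathbb V_\C$ \cite{simpson}. In particular $\theta$ kills no subsheaf of $H$ of positive degree.

For $v,w\in H^0(H(-1))$ we have $\theta(v,w)=b(v,w)\,q$, with $b$ a symmetric bilinear form. Suppose that $v_0\in H^0(H(-2))$. Then $l\cdot\theta(v_0,w)\in\C q$ for every linear form $l$. This forces $\theta(v_0,w)=0$ for all $w$, and hence $v_0=0$. So $H=\oh(1)^j$ for some $j$, and $b$ is non-degenerate for the same reason.

Diagonalizing $b$ writes the Higgs bundle as $j$ copies of the stable Higgs bundle $(\oh(1)\oplus\oh(-1),q)$. Therefore $\mathbb V_\C=\mathbb V_0^{\oplus j}$, with $\mathbb V_0$ irreducible of rank $2$. The monodromy at each point of $S$ is unipotent, and it is non-trivial because $q$ has a pole there.

The $\Q$-algebra generated by the monodromy of $\mathbb V$ is thus a quaternion algebra with a non-zero nilpotent element. So it is split, and $\mathbb V=\mathbb V_1^{\oplus j}$ over $\Q$. All flat endomorphisms of $\mathbb V$ have type $(0,0)$, since $\mathbb V_0$ already occupies both Hodge types. Hence this is a decomposition of variations of Hodge structure, and $\mathbb V_1$ comes from an elliptic fibration. That fibration is semistable with singular set $S$. Its Hodge bundle has degree $1$, so it is rational.
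\epf

\section{Covers of the moduli space}
\label{covers}

Let $Y$ be as in Theorem \ref{seven}, and put $\ep=1/(7d(d+2))$. The class $\ka$ is ample on $Y$. We will use the theorem of \cite{bdpp}: a divisor on a smooth projective variety is pseudo-effective if it has non-negative degree on the general member of every covering family of curves.

\bpoint{Strata}
For a stable graph with vertices $v$, consider the gluing map $\prod_v\Mbar_{g_v,k_v}\to\Mbar_{g,k}$. Let $W$ be its reduced fiber product with $Y$. By the local form of the cover, $W$ is smooth and projective, and $W\to Y$ is finite and unramified. The {\em interior} of $W$ is the open set where the curves attached to the vertices are all smooth. On $W$ we have $\ka=\sum_v\ka_v$, with at most $d$ terms.

The bundle $\Omega_W$ is a subsheaf of the pullback of the logarithmic cotangent bundle of the product. It is obtained by replacing each generator $dt_p/t_p$ by $y_p\,dt_p/t_p$, where $t_p=y_p^{N_p}$. Each such residue condition involves only one factor, so
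$$
\Omega_W=\bigoplus_v\Omega_v.
$$
Let $\gamma:B\to W$ be a map from a smooth projective curve whose image meets the interior. Then $\gamma^*\Omega_v$ is the bundle $E\langle m_p/N_p\rangle$ of the family attached to $v$. Since $N_p\geq7$, Theorem \ref{positive}(a) gives, whenever $\Omega_v\neq0$,
\begin{equation}\label{stratum}
\mu(\gamma^*\Omega_v)\geq\ep\deg\gamma^*\ka_v .
\end{equation}

A holomorphic map from a connected manifold to $Y$ lifts, after a finite \'etale cover, to some $W$ whose interior it meets. (Take the graph of the general curve in the family.)

\noindent{\em Proof of Theorem \ref{seven}.}
(a) Lift a given curve in $Y$ to a stratum $W$ as above. On this curve, $\Omega_Y$ is an extension of $\Omega_W$ by the conormal bundle of $W$. The first is nef by (\ref{stratum}). The second is a sum of line bundles, one for each edge of the graph, and a positive power of each has class $\psi+\psi'$. So it is nef too, and hence $\Omega_Y$ is nef.

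Let $\xi$ be the class of $\oh(1)$ on $\proj(\Omega_Y)$, the space of one-dimensional quotients. Let $V$ be a positive-dimensional subvariety not lying over $\Delta$. By (\ref{stratum}) for $W=Y$, the class $\xi-\ep\ka$ is pseudo-effective on a resolution of $V$. Since $\xi+j\ka$ is ample for large $j$, the restriction $\xi|_V$ is big. By Nakamaye's theorem \cite{nakamaye}, the augmented base locus of a nef and big class is the union of the subvarieties on which it is not big. This proves (a).

(b) Let $V$ be a resolution of a positive-dimensional subvariety of $Y$. A finite \'etale cover does not change the Kodaira dimension, so we may assume that $V$ maps to some $W$ and meets its interior. Let $B\to V$ be the normalization of a general member of a covering family of curves. Let $Q$ be the image of the generically surjective map $\Omega_W|_B\to\Omega_V|_B$.

Choose $v$ with $\ka_v\cdot B\geq(\ka\cdot B)/d>0$. The family attached to $v$ varies along $B$, so the image $Q_v\subset Q$ of $\Omega_v|_B$ is non-zero. By (\ref{stratum}), $\deg Q_v\geq\ep\,\ka_v\cdot B$ and $\deg(Q/Q_v)\geq0$. Thus
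$$
K_V\cdot B\geq\deg Q\geq(\ep/d)\,\ka\cdot B.
$$
So $K_V-(\ep/d)\ka$ is pseudo-effective, and $K_V$ is big.

(c) By Brody's lemma, it suffices to exclude a non-constant holomorphic map $\gamma:\C\to Y$ with bounded derivative. Lift $\gamma$ to some $W$ whose interior it meets. The derivative remains bounded, and it has components $\gamma'_v$ in the bundles $\Omega_v^\vee$. Let $I$ be the set of $v$ with $\gamma'_v\not\equiv0$. These components lift $\gamma$ to the fiber product over $W$ of the $\proj(\Omega_v)$, $v\in I$. Let $V$ be the Zariski closure of the lifted curve, and let $\xi$ be the sum of the tautological classes.

For $v\notin I$ the map from $V$ to $\Mbar_{g_v,k_v}$ is constant. So on $V$ we have $\ka\equiv\sum_{v\in I}\ka_v$. As in (a), it follows from (\ref{stratum}) that $\xi|_V$ is big. The lifted curve is Zariski dense in $V$, so its Nevanlinna characteristic with respect to $\xi$ tends to infinity. On the other hand, $\bigotimes_{v\in I}\gamma'_v$ is a bounded non-zero holomorphic section of the pullback of $\oh(-\xi)$. By Jensen's formula the characteristic is bounded above, a contradiction.

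Finally, suppose that $g\geq1$ and that the orders at non-separating nodes are at most $6$. Vary an elliptic tail attached to a fixed smooth curve (or take all of $\Mbar_{1,1}$ if $(g,k)=(1,1)$). A component $B$ of the preimage in the corresponding stratum is \'etale over $\mathcal M_{1,1}$, and its cusps have $m_p\leq6$. Hence
$$
\deg\Omega_B=\sum_p\,(m_p/6-1)\leq0,
$$
and $Y$ contains a rational or elliptic curve.
\epf

\section{Earlier results}
\label{earlier}

\epoint{Zariski and Vakil}
The divisor $\ZZZ$ and its degree $3762$ go back to Zariski, with a related count by Zeuthen. Vakil \cite{vakil} gives the history, and the links with covers of genus $3$ and $4$. Patel \cite{patel} computes the degrees of other loci of sums of two powers. In genus $1$, the inequality $\rho(S)\geq\#S/12$ follows from the usual count of moduli of elliptic surfaces. The content of Theorem \ref{twelve} is that raising the genus never helps.

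\epoint{Arakelov, Beauville and Tan}
For fixed $g\geq2$ and $S$ there are finitely many non-isotrivial fibrations \cite{arakelov}; for bounds on their number see \cite{caporaso}, \cite{heier}. Beauville showed that a non-isotrivial semistable fibration over $\proj^1$ has at least four singular fibers \cite{b1}, and classified the elliptic fibrations with exactly four \cite{b2}. Tan showed that there are at least five when $g\geq2$ \cite{tan}. These results settle the case $\#S=4$. The adjoint divisor $K_{\tX}+F$ of Lemma \ref{degrees} is studied by Tan, Tu and Zamora \cite{ttz}.

Applying the Hodge index theorem to a section, as in (\ref{index}), is an old device of Arakelov and Szpiro. Correcting $\om$ by a function on the dual graph is in the spirit of Zhang's admissible pairing \cite{zhang}. Our correction depends on each node separately, which keeps the threshold independent of the genus.

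\epoint{Landesman and Litt}
In \cite{ll} it is shown that a geometric local system with infinite monodromy on a very general pointed curve of genus $b$ has rank at least $2\sqrt{b+1}$. This gives no restriction on fibrations over $\proj^1$. The idea that global sections of a twisted Hodge-theoretic bundle obstruct deformations of the base, used in Lemma \ref{relations}, is also central to their work.

\epoint{Nadel and Brunebarbe}
Hyperbolicity of compactified moduli spaces at high level goes back to Nadel \cite{nadel}. Brunebarbe \cite{brunebarbe} proved that all subvarieties are of general type at high level, for locally symmetric varieties, with explicit levels for $\mathcal A_g$ that grow with $g$. For positivity of $\Omega_{\Mbar_g}(\log\Delta)$, which is Theorem \ref{positive} with no condition on the residues, see \cite{mvz}.

\section{Further questions}
\label{questions}

\epoint{The singular sets}
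(a) For fixed $n$, the singular sets of non-isotrivial semistable fibrations lie in countably many subvarieties of codimension at least $n/12$. Are they Zariski dense in $\Sym^n\proj^1$? Our method cannot decide this, as it says nothing about sets of algebraic numbers.

(b) Elliptic fibrations with $n$ nodal fibers have $n/6-1$ relations, and Theorem \ref{twelve} is an equality only at $n=12$. Is $\rho(S)\geq\#S/6-1$ in every genus? Does Theorem \ref{twelve} hold for semistable abelian varieties of every dimension?

\epoint{Order six}
When $d\geq4$, inequality (\ref{index}) allows $\ep_p=\eta=1/3$ in Proposition \ref{criterion}, so $E\langle m_p/6\rangle$ is nef. If the same holds for the finitely many types with $d\leq3$, then $\Omega_Y$ is nef as soon as all orders are at least $6$. We have not proved this. The elliptic tail shows that $6$ would be optimal.

}

\end{document}
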